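\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{problemX}{Problem}
\newtheorem*{theoremX}{Theorem}
\newtheorem*{corollaryX}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
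\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Finite connected Hopf algebras are Nichols algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected Hopf algebra in a unitary braided fusion category is a Nichols algebra. This settles the conjecture of Andruskiewitsch and Schneider that a finite-dimensional pointed Hopf algebra in characteristic zero is generated by grouplike and skew-primitive elements, for all finite groups.

The proof uses no classification and no explicit relations. We apply Hodge theory to the local systems behind generalized Selberg integrals, and we find that the quantum dimensions of the Jantzen layers of Verma modules alternate in sign. As a consequence, a generator and a defining relation of a finite Nichols algebra never have the same isomorphism type.

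In conformal field theory, the result identifies the Hopf algebra of a free-field realization as a Nichols algebra, also when the braiding is not diagonal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}

The \emph{Nichols algebra} $\B(X)$ of an object $X$ in a braided tensor category is the smallest graded Hopf algebra generated by $X$ as a space of primitive elements. The best known examples are the Borel parts of small quantum groups.

In conformal field theory, Nichols algebras describe \emph{screening operators}. Lentner \cite{Len21} proved that non-local screenings on a lattice vertex algebra satisfy the relations of a diagonal Nichols algebra. He did so by writing their structure constants as quantum symmetrizers of generalized Selberg integrals. He expected Nichols algebras to play the same role over any vertex algebra. He also proposed to obtain logarithmic vertex algebras from rational ones and Nichols algebras, in analogy with the Andruskiewitsch-Schneider program \cite{AS10} for pointed Hopf algebras.

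Both programs meet the same obstacle. General principles attach to a pointed Hopf algebra, or to a free-field realization \cite{CLR23,Len25}, \emph{some} finite connected Hopf algebra in a braided category. Root systems and classification results, however, are only available for Nichols algebras. So one has to solve the following problem.

\begin{problemX}[Generation in degree one]
Show that a finite connected Hopf algebra in a braided fusion category over $\C$ is a Nichols algebra.
\end{problemX}

For Yetter-Drinfeld modules over a finite group $G$, the graded case is equivalent to the conjecture in \cite[Conjecture 1.4]{AS00} that finite-dimensional pointed Hopf algebras are generated by grouplike and skew-primitive elements. The statement fails in infinite dimension and in positive characteristic, see Example~\ref{exm_fail}.

We recall what was known. For abelian $G$ the conjecture was proven in \cite{AS10} under restrictions on the order of $G$, and by Angiono \cite{Ang13} in general. The ungraded statement for diagonal braidings is due to Angiono, Kochetov and Mastnak \cite{AKM15}. For non-abelian $G$ the conjecture has been verified in a number of families, see for example \cite{AG03,GG11,ALS23}. These proofs work with known Nichols algebras and inspect their relations. To our knowledge the general case has remained open. The conditional proof of the logarithmic Kazhdan-Lusztig correspondence in \cite{Len25} uses \cite{Ang13,AKM15} at exactly this point, for lattice vertex algebras.

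\subsection{Main Results}

We solve the problem for all unitary braided fusion categories. These include the Drinfeld centers of all pointed fusion categories. They also include the representation categories of positive-definite lattice vertex algebras and of affine Lie algebras at positive integer level.

\begin{theoremX}[\ref{thm_Nichols}]
Every connected Hopf algebra in a unitary braided fusion category is isomorphic to the Nichols algebra of its primitive elements.
\end{theoremX}

\begin{corollaryX}[\ref{cor_AS}]
Every finite-dimensional pointed Hopf algebra over an algebraically closed field of characteristic zero is generated by grouplike and skew-primitive elements.
\end{corollaryX}

The reason is a parity phenomenon. For a Nichols algebra $\B$, the generators form $\Tor_1^\B(\one,\one)$ and the defining relations form $\Tor_2^\B(\one,\one)$.

\begin{theoremX}[\ref{thm_parity}]
If $\B$ is finite, then no simple object occurs both in $\Tor_i^\B(\one,\one)$ and in $\Tor_j^\B(\one,\one)$ with $i-j$ odd.
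\end{theoremX}

For diagonal braidings, the case of generators and relations was checked relation by relation in \cite{Ang13,AKM15}. We obtain it from an invariant. A simple object $\mu$ determines a simple Yetter-Drinfeld module $L(\mu)$ over $\B$. We prove that the quantum dimension of $L(\mu)$ has sign $(-1)^i$ whenever $\mu$ occurs in $\Tor_i^\B(\one,\one)$.

The idea is as follows. Because $\B$ is finite, the dual of a Verma module is again a Verma module. The evaluation pairing between the two spans a one-dimensional space, which has a geometric description on a configuration space with two marked points. So it is a Hodge class. Its components in the Jantzen layers are then Hodge classes of one and the same type, and by the Hodge-Riemann relations their norms have the same sign. On the other hand these norms can be computed algebraically. Dualizing reverses the Jantzen parameter, and so the norm in layer $i$ is $(-1)^i$ times a quantum dimension.

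We use two published theories. The first is the correspondence of Kapranov and Schechtman \cite{KS20} between graded bialgebras and perverse sheaves on symmetric products, which grew out of \cite{SV91,BFS98}. The second is Saito's theory of Hodge modules \cite{Sai88,Sai90}. From it we need mainly that Jantzen filtrations are weight filtrations, an idea of Gabber and Beilinson-Bernstein \cite{BB93}, and that Jantzen forms are polarizations, as formulated by Davis and Vilonen \cite{DV22}. A comparable sign rule for superdimensions of $\mathfrak{gl}(m|n)$-modules was found by other methods in \cite{HW21}.

\subsection{Annotated Table of Content}~

\smallskip\noindent
{\sc 2. Verma Modules over Nichols Algebras.} This section is algebraic. We define Jantzen filtrations and compute their behaviour under duality. Finiteness of $\B$ is used here.

\smallskip\noindent
{\sc 3. Sheaves on Configuration Spaces.} We state the results we quote and translate modules into sheaves. Unitarity is used here.

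\smallskip\noindent
{\sc 4. The Sign Theorem.} We prove the alternation of quantum dimensions and deduce the parity of $\Tor$.

\smallskip\noindent
{\sc 5. Examples.} We illustrate the signs in rank one and for a non-diagonal Nichols algebra.

\smallskip\noindent
{\sc 6. Applications.} We prove generation in degree one and apply it to Hopf algebras and to vertex algebras.

\section{Verma Modules over Nichols Algebras}

\subsection{Yetter-Drinfeld Modules}

Throughout, $\cS$ is a unitary braided fusion category over $\C$ with braiding $c$. We write $c^2$ for the double braiding. For the following notions see \cite{Bes97,HS20}.

The Nichols algebra $\B(X)=T(X)/I$ is the quotient of the tensor algebra by the kernel of the quantum symmetrizer. It is the unique graded Hopf algebra with $\one$ in degree zero that is generated by its degree one part $X$ and has no other primitives. We have
\begin{equation}\label{eq_Tor}
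\Tor_1^{\B(X)}(\one,\one)=X,\qquad \Tor_2^{\B(X)}(\one,\one)=I/(XI+IX).
\end{equation}

\emph{In Sections 2--4 we fix $X\neq0$ such that $\B=\B(X)$ is finite, with top degree $N$.} Then $\B_N$ is invertible. By the Frobenius property \cite{BKLT00}, duals of free modules are free and duals of cofree comodules are cofree.

Let $\cD$ be the category of $\Z$-graded Yetter-Drinfeld modules over $\B$ in $\cS$. It is a rigid braided abelian category. We write $M\langle k\rangle$ for $M$ with degrees raised by $k$. An object $\lambda$ of $\cS$, placed in degree $0$, has a \emph{Verma module} $\Delta(\lambda)$ and a \emph{dual Verma module} $\nabla(\lambda)$. They are characterized by
$$\Hom(\Delta(\lambda),M)=\Hom(\lambda,M^{\mathrm{co}\B}),\qquad \Hom(M,\nabla(\lambda))=\Hom(M/\B^+M,\lambda).$$
Both have underlying object $\B\otimes\lambda$. The first is a free module and the second is a cofree comodule. The identity of $\lambda$ induces $\sigma:\Delta(\lambda)\to\nabla(\lambda)$, whose image we call $L(\lambda)$.

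If $\lambda$ is simple, then $\Delta(\lambda)$ and $\nabla(\lambda)$ have only scalar endomorphisms and $L(\lambda)$ is simple. All simple objects of $\cD$ are of the form $L(\lambda)\langle k\rangle$, and $L(\one)=\one$.

\begin{definition}
For $M\in\cD$ we consider the morphisms
$$\ev:M^*\otimes M\to\one,\qquad \coev':=c\circ\coev:\one\to M^*\otimes M,$$
and we call $d(M):=\ev\circ\coev'\in\C$ the \emph{quantum dimension} of $M$.

Let $\Pi$ be the smallest set of simple objects of $\cS$ that contains $\one$ and has the following property: if $\lambda\in\Pi$ and $L(\mu)\langle k\rangle$ is a composition factor of $\Delta(\lambda)$, then $\mu\in\Pi$.
\end{definition}

The number $d$ is additive, it is invariant under shifts, and $d(\one)=1$. No ribbon structure is needed.

\begin{lemma}\label{lm_linked}
For $\lambda\in\Pi$ and $M=\Delta(\lambda)$ or $M=\nabla(\lambda)$ we have $\ev\circ c^2=\ev$ and $c^2\circ\coev'=\coev'$.
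\end{lemma}
\begin{proof}
Define $\kappa_M:M\to M$ by $\ev\circ c^2=\ev\circ(1\otimes\kappa_M)$. This is natural in $M$, it commutes with shifts, and $\kappa_\one=1$. On $\Delta(\lambda)$ it is a scalar. So it is the same scalar on all composition factors of $\Delta(\lambda)$, and also on $\nabla(\lambda)\supset L(\lambda)$. By induction this scalar is $1$ for all $\lambda\in\Pi$. The argument for $\coev'$ is the same.
\end{proof}

\subsection{Jantzen Filtrations}

A \emph{deformation} of a morphism $\sigma:A\to B$ in an abelian category is a compatible system of morphisms $\sigma_m:A_m\to B_m$ between flat $\C[t]/t^m$-objects, with $\sigma_1=\sigma$. It defines two filtrations:
\begin{itemize}
\item $J^iA$ is the image of $\ker\sigma_i$ in $A$, and $J^0A=A$.
\item $J_iB$ is the intersection of the image of $\sigma_{i+1}$ with $t^iB_{i+1}\cong B$, and $J_{-1}B=0$.
\end{itemize}
Dividing by $t^i$ gives the \emph{Jantzen isomorphism}
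$$\sigma^{(i)}:\ \gr^iA:=J^iA/J^{i+1}A\ \longrightarrow\ \gr_iB:=J_iB/J_{i-1}B.$$
Exact functors preserve this construction.

To deform Verma modules, we enlarge $\cS$ to the category of graded objects with a nilpotent endomorphism $\tau$ of degree zero. On tensor products $\tau$ acts by the Leibniz rule. The braiding is $c\circ\exp(n\otimes\tau)$, where $n$ is the degree. On $\B$ we put $\tau=0$. The Verma modules of $\lambda\otimes\C[t]/t^m$ with $\tau=t$ then give a deformation of $\sigma:\Delta(\lambda)\to\nabla(\lambda)$. We have $\gr^0\Delta(\lambda)=L(\lambda)$.

Explicitly, $\sigma$ sends $b\otimes v$ to $b^{(1)}S(b^{(2)})\otimes v$, with the double braiding of $b^{(2)}$ and $v$ inserted. Its deformation is therefore a polynomial in $e^t$ whose constant term is the identity. In particular it is invertible over $\C((t))$.

\subsection{Duality}

Fix a simple $\lambda$ and put $\lambda'=(\B_N\otimes\lambda)^*$, which is simple again. We abbreviate $\Delta=\Delta(\lambda)$, $\nabla=\nabla(\lambda)$, $\Delta'=\Delta(\lambda')$, $\nabla'=\nabla(\lambda')$, with canonical maps $\sigma$ and $\sigma'$.

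\begin{lemma}\label{lm_duality}
We have $\Delta'\cong\Delta^*\langle N\rangle$ and $\nabla'\cong\nabla^*\langle N\rangle$. There are $g\geq0$ and $\chi\in\C^\times$ such that $J^{g+1}\Delta=0$ and the following holds for $i+j=g$.
\begin{enumerate}[a)]
\item The restriction of $\ev:\Delta'\otimes\Delta\to\one\langle N\rangle$ to $J^j\Delta'\otimes J^i\Delta$ factors through a perfect pairing on $\gr^j\Delta'\otimes\gr^i\Delta$.
\item The image of $\coev':\one\langle N\rangle\to\nabla'\otimes\nabla$ in $\nabla'/J_{j-1}\otimes\nabla/J_{i-1}$ lies in $\gr_j\nabla'\otimes\gr_i\nabla$.
\item If $\pi$ is an idempotent endomorphism of $\gr^i\Delta$ with image $M$, then these induced maps satisfy
$$\ev\circ(1\otimes\pi)\circ\big(\sigma'^{(j)}\otimes\sigma^{(i)}\big)^{-1}\circ\coev'=(-1)^j\chi^{-1}\,d(M).$$
\end{enumerate}
\end{lemma}
\begin{proof}
The dual of $\Delta$ is a free $\B$-module with lowest component $\lambda'$. Comparing Frobenius-Perron dimensions shows that this component generates it, so it is a Verma module. Dually, the dual of $\nabla$ is a dual Verma module. The same holds for the deformations. On a dual object $\tau$ acts as \emph{minus} the transpose. Hence the $\C[[t]]$-linear duals of the deformed $\Delta,\nabla$ are the deformed $\Delta',\nabla'$ with parameter
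$$t'=-t.$$

The composite $\sigma^*\sigma'$ is an endomorphism of the deformed $\Delta'$, hence a power series. It is nonzero because both maps are invertible over $\C((t))$. Write it as $\chi t^g+\cdots$ with $\chi\neq0$.

Since $\cS$ is semisimple, we can put $\sigma$ into Smith normal form on each multiplicity space, say $\sigma e_a=t^{n_a}f_a$. In the dual bases we get
$$\sigma'e_a^*=(\chi t^{g}+\cdots)\,t^{-n_a}f_a^*.$$
So $n_a\leq g$. The vectors $e_a,f_a$ have Jantzen level $n_a$, and $e_a^*,f_a^*$ have level $g-n_a$. This proves a) and b). To get $\sigma'^{(j)}$ we have to divide by $t'^j=(-1)^jt^j$, so
$$\sigma'^{(j)}=(-1)^j\chi\,\big((\sigma^{(i)})^*\big)^{-1}.$$
Now c) follows from the naturality of $\ev$ and $\coev'$.
\end{proof}

\subsection{Pairs of Modules}\label{subsec_pairs}

We next encode a pair of modules by a bialgebra. Add two further gradings $k_1,k_2\in\{0,1\}$ to our category, and discard in tensor products all components with some $k_i\geq2$. Add also a second nilpotent endomorphism $\upsilon$, commuting with $\tau$, and multiply the braiding by $\exp(k_2\otimes\upsilon)$. The result is a braided abelian category with biexact tensor product. On $\B$ we put $k_1=k_2=0$ and $\upsilon=0$.

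Let $M_1,M_2,Z$ be Yetter-Drinfeld modules in degrees $n\geq0$, with $(k_1,k_2)$ equal to $(1,0)$, $(0,1)$ and $(1,1)$ respectively. Put $M_{12}=(M_1\otimes M_2)\oplus(M_2\otimes M_1)$. A bialgebra structure on
$$K=\one\oplus M_1\oplus M_2\oplus Z$$
is the same as a pair of morphisms $M_{12}\to Z\to M_{12}$ whose composite is the quantum symmetrizer $\left(\begin{smallmatrix}1&c\\c&1\end{smallmatrix}\right)$. For fixed $M_2$ such bialgebras form an abelian category. We need three of them:
\begin{itemize}
\item $K_!(M_1,M_2)$, where the first morphism is the identity.
\item $K_*(M_1,M_2)$, where the second morphism is the identity.
\item $K(Z)$, where $M_1=0$.
\end{itemize}

\begin{lemma}\label{lm_pairs}
The canonical morphism $K_!\to K_*$ has kernel $K(\ker(1-c^2))$ and cokernel $K(\coker(1-c^2))$, where $c^2$ acts on $M_1\otimes M_2$. Deform it by replacing $M_1$ with $M_1\otimes\C[u]/u^m$, where $\upsilon=u$. Then the map
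$$D:\ J^1K_!\twoheadrightarrow\gr^1K_!\xrightarrow{\ \sim\ }\gr_1K_*\hookrightarrow K_*/J_0K_*$$
is the negative of the composite $\ker(1-c^2)\to M_1\otimes M_2\to\coker(1-c^2)$.
\end{lemma}
\begin{proof}
The identifications are $x\mapsto(x,-cx)$ and $(x,y)\mapsto x-cy$. If $c^2x=x$, then the deformed symmetrizer sends $(x,-cx)$ to $(x-e^ux,0)$, which is $(-ux,0)$ modulo $u^2$.
\end{proof}

\section{Sheaves on Configuration Spaces}

\subsection{Bialgebras as Perverse Sheaves}

For $\gamma\in\N_0^r$ let $\Sym^\gamma(\C)=\prod_i\Sym^{\gamma_i}(\C)$ be the space of colored divisors, stratified by the diagonals.

\begin{fact}[Kapranov-Schechtman {\cite{KS20}}]\label{fact_KS}
Let $A$ be an $\N_0^r$-graded bialgebra with $A_0=\one$ in a braided abelian category with biexact tensor product. There are perverse sheaves $\mathfrak L_\gamma(A)$ on $\Sym^\gamma(\C)$ with values in this category, functorial in $A$, with the following properties.
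\begin{enumerate}[(K1)]
\item Over divisors contained in disjoint discs, $\mathfrak L_\gamma(A)$ is the external tensor product of the sheaves for the single discs. Moving the discs around each other acts by the braiding.
\item $\mathfrak L_\gamma(A)$ is functorially represented by a complex of sheaves whose stalks are direct sums of products $A_{\gamma^1}\otimes\cdots\otimes A_{\gamma^s}$ with $\sum_a\gamma^a=\gamma$.
\item The stalk at the origin has cohomology $H^{-i}=\Tor_i^A(\one,\one)_\gamma$. Dually, the costalk is computed by the cobar complex of $A$.
\item If $A=\B(X)$, then $\mathfrak L_n(A)$ is the intersection cohomology sheaf of the local system given by the braid group action on $X^{\otimes n}$, up to the sign character.
\end{enumerate}
\end{fact}

The article \cite{KS20} treats $r=1$. For general $r$ apply it to the total degree. The stalks in (K2) then decompose according to the multidegree at each point of the divisor, and this lifts the complex to $\Sym^\gamma(\C)$. See also \cite{KS22} for gradings by general monoids.

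A sheaf $F$ with values in $\cS$ is the same as the collection of its \emph{multiplicity sheaves} $\Hom(\mu,F)$ for simple $\mu$. These are ordinary perverse sheaves. Hodge-theoretic statements about $F$ always refer to them.

\subsection{Marked Points}

We apply Fact~\ref{fact_KS} to the bosonization $A=K\#\B$, graded by $(n,k_1,k_2)$. Put
$$Y_n=\Sym^n(\C)\times\C^2=\{(z_1,\dots,z_n;y_1,y_2)\},\qquad \F_n(K)=\mathfrak L_{(n,1,1)}(A).$$
Let $j:Y_n^\circ\to Y_n$ be the open subset $y_1\neq y_2$. By (K1) the restriction of $\F_n(K)$ to $Y_n^\circ$ depends only on $M_1$ and $M_2$. We call it $\F_n^\circ(M_1,M_2)$. For a single module $M=M_2$ we have the sheaf $\F_n(M)=\mathfrak L_{(n,0,1)}(A)$ on $\Sym^n(\C)\times\C$, with one marked point $y$.

Let $U_k$ be the locally closed subset where exactly $k$ of the points $z_a$ are equal to the marked point under consideration. Let $\delta$ be the constant perverse sheaf on the small diagonal of $Y_N$. For an invertible function $f$ we denote by $f^t$ the local system over $\C[t]/t^m$ with monodromy $e^t$ around $f=0$.

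\begin{lemma}\label{lm_dictionary}~
\begin{enumerate}[a)]
\item The functors $\F_n(M)$, $\F_n^\circ(M_1,M_2)$ and $\F_n(K)$ are exact, in each module and for fixed $M_2$ respectively. The stalk of $\F_n(M)$ at the origin has $H^{-i-1}=\Tor_i^\B(\one,M)_n$. In particular $M=0$ if all $\F_n(M)$ vanish.
\item The functor $\F_n$ sends $\Delta(\mu)\langle k\rangle$, $\nabla(\mu)\langle k\rangle$ and $L(\mu)\langle k\rangle$ to the $!$-extension, the $*$-extension and the intermediate extension of one and the same sheaf on $U_k$. For $k=0$ this sheaf is the intersection cohomology sheaf of a unitary local system, and the deformation in $t$ twists it by $f^t$ with $f=\prod_a(z_a-y)$. The statements on extensions and twists also hold in each variable of $\F_n^\circ$.
\item We have $\F_n(K_!)=j_!\F_n^\circ(M_1,M_2)$ and $\F_n(K_*)=j_*\F_n^\circ(M_1,M_2)$. The deformation in $u$ twists $\F_n^\circ$ by $(y_1-y_2)^u$. Moreover $\F_N(K(\one\langle N\rangle))=\delta\otimes\one$.
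\end{enumerate}
\end{lemma}
\begin{proof}
Exactness follows from (K2), since exactly one tensor factor has $k_1=1$ and exactly one has $k_2=1$.

Let $K=K_!$. Then $A$ is free as a right $\B$-module, and there is an exact sequence of left $A$-modules
$$0\to A\otimes_\B(M_1\oplus M_2)\to A\otimes_\B\one\to\one\to0.$$
Hence $\Tor_{i+1}^A(\one,\one)$ equals $\Tor_i^\B(\one,M_2)$ for $(k_1,k_2)=(0,1)$, likewise for $(1,0)$, and it vanishes for $(1,1)$. The dual statements hold for the cobar complex of $K_*\#\B$. With (K3) this proves a). With (K1) it also shows that $\F_n(K_!)$ has no stalks and $\F_n(K_*)$ has no costalks along $y_1=y_2$.

The module $\Delta(\mu)\langle k\rangle$ is free on generators in degree $k$. So by a) and (K1) its sheaves have no stalks outside $U_k$. Dually the sheaves of $\nabla(\mu)\langle k\rangle$ have no costalks outside $U_k$. The map $\sigma$ is an isomorphism in degrees $\leq k$, so it induces an isomorphism on $U_k$. Its image is therefore the intermediate extension.

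On $U_0$ we get an intersection cohomology sheaf by (K1) and (K4). Its local system comes from the braid group action on the spaces $\Hom(\nu,X^{\otimes n}\otimes\mu)$, which is unitary. The twists are read off from (K1) and our definition of the braiding. Finally, by (K1) the sheaf $\F_N(K(\one\langle N\rangle))$ is supported on the small diagonal, and by (K3) its stalk is $\one$ in degree $-1$.
\end{proof}

\subsection{Hodge Modules}

We use mixed Hodge modules with complex coefficients \cite{Sai88,Sai90,SS}, and we suppress Tate twists. Let $P^\dagger$ denote the complex conjugate of the Verdier dual of $P$. A polarization of a pure module is in particular an isomorphism $S:P\to P^\dagger$ that is Hermitian up to a fixed constant. We need the following facts.

\begin{fact}\label{fact_Hodge}~
\begin{enumerate}[(H1)]
\item The intersection cohomology sheaf of a unitary local system is a polarized pure Hodge module. Pure modules are semisimple as perverse sheaves. Their decomposition by supports is an orthogonal decomposition of Hodge modules.
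\item For mixed Hodge modules $P,Q$, the space $\Hom(P,Q)$ of morphisms of perverse sheaves carries a functorial mixed Hodge structure. If $P,Q$ are pure and polarized, then it is pure and polarized by $(x,y)\mapsto x^\dagger S_Qy$ when $P$ is simple. In particular, for $y\neq0$ of pure Hodge type, $y^\dagger S_Qy$ is nonzero. For fixed $P$, its argument depends only on the type of $y$ and the weight of $Q$.
\item Let $f$ be a regular function on a smooth variety and $\iota$ the inclusion of $\{f\neq0\}$. Let $(P,S)$ be polarized of weight $w$ on this open set. The Jantzen filtrations of $\sigma:\iota_!(f^tP)\to\iota_*(f^tP)$ are the weight filtrations:
$$J^i\iota_!P=W_{w-i}\,\iota_!P,\qquad J_i\,\iota_*P=W_{w+i}\,\iota_*P.$$
There is a universal constant $\zeta\in\C^\times$ such that $\zeta^i\,\iota_*(S)\circ\sigma^{(i)}$ is a polarization of $\gr^i\iota_!P$.
\item If $P$ has weights $\leq w$, then $H^m$ of its stalks has weights $\leq w+m$. If $P$ has weights $\geq w$, then $H^m$ of its global sections has weights $\geq w+m$.
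\end{enumerate}
The constructions in (H1) and (H3) are additive and local in the analytic topology.
\end{fact}

Statement (H3) is Saito's polarization on the primitive parts of nearby cycles, rewritten as in \cite{BB93}. For this formulation see \cite[Section 3]{DV22}. The value of $\zeta$ depends on conventions and will cancel.

\subsection{Purity of Jantzen Layers}

\begin{lemma}\label{lm_purity}
Let $\lambda$ be a simple object of $\cS$.
\begin{enumerate}[a)]
\item Each layer $\gr^i\Delta(\lambda)$ is semisimple in $\cD$.
\item For $i\geq1$, every simple summand of $\Tor_i^\B(\one,L(\lambda))$ is also a summand of $\Tor_{i-1}^\B(\one,\gr^1\Delta(\lambda))$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lm_dictionary} and (H3), the sheaves $\F_n(J^i\Delta(\lambda))$ form the weight filtration of $\F_n(\Delta(\lambda))$.

a) The sheaves of $\gr^i\Delta(\lambda)$ are pure, hence semisimple. So it suffices to show that a module $M$ is semisimple if all $\F_n(M)$ are. Let $\mu=M_k$ be its lowest component. There are maps
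$$\Delta(\mu)\langle k\rangle\to M\to\nabla(\mu)\langle k\rangle$$
with composite $\sigma$. A semisimple quotient of a $!$-extension has no constituent supported on the boundary. The same holds for a semisimple subobject of a $*$-extension. So by Lemma~\ref{lm_dictionary} both maps have image $L(\mu)\langle k\rangle$. This semisimple module therefore splits off, and we conclude by induction.

b) Fix a degree $n$. We may assume $n>0$, since $\Tor_i$ vanishes in degree $0$. Let $w$ be the weight of the pure module $\F_n(L(\lambda))$. Scaling contracts our space to the origin and preserves the strata. Hence the stalk at the origin is equal to the global cohomology, and by (H4) the space $H^{-i-1}(\F_n(L(\lambda))_0)$ is pure of weight $w-i-1$.

The stalk of $\F_n(\Delta(\lambda))$ vanishes, so this space is isomorphic to $H^{-i}(\F_n(J^1\Delta(\lambda))_0)$. By (H4) the space $H^{-i}(\F_n(J^2\Delta(\lambda))_0)$ has weights $\leq w-i-2$, so it maps to zero there. We obtain an injection
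$$H^{-i-1}\big(\F_n(L(\lambda))_0\big)\hookrightarrow H^{-i}\big(\F_n(\gr^1\Delta(\lambda))_0\big)$$
for each multiplicity sheaf. The claim follows from Lemma~\ref{lm_dictionary}~a).
\end{proof}

\section{The Sign Theorem}

In this section we work on $Y=Y_N$ and drop the index $N$. All sheaves on $Y$ and $Y^\circ$ are replaced by their multiplicity sheaf for the unit object. We fix a polarization of $\delta$ and use it to identify $\delta^\dagger$ with $\delta$.

\subsection{A Positivity Lemma}

Let $(P,S)$ be a polarized Hodge module of weight $w$ on $Y^\circ$. As in Lemma~\ref{lm_pairs}, the twist by $(y_1-y_2)^u$ defines a map
$$D:\ J^1j_!P\twoheadrightarrow\gr^1j_!P\xrightarrow{\ \sigma^{(1)}\ }\gr_1j_*P\hookrightarrow j_*P/J_0j_*P$$
from the kernel to the cokernel of $j_!P\to j_*P$. The image of the latter map is the intermediate extension, which has no subobject or quotient supported on $y_1=y_2$. So every $x:j_*P\to\delta$ factors through the cokernel, and $y:=j_!(S^{-1})\circ x^\dagger$ maps $\delta$ into the kernel. We can thus define
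$$\nu(P,x):=x\circ D\circ y\ \in\ \Hom(\delta,\delta)=\C.$$

\begin{lemma}\label{lm_positivity}
Suppose that $x\neq0$ spans a mixed Hodge substructure of $\Hom(j_*P,\delta)$, of type $(p,q)$. Whether $\nu(P,x)$ vanishes depends only on $p,q,w$. If it does not vanish, then its argument depends only on $p,q,w$.
\end{lemma}
\begin{proof}
The morphism $y$ spans a substructure of $\Hom(\delta,W_{w-1}j_!P)$, whose type is determined by $p,q,w$. Let $\bar y$ be its image in $\Hom(\delta,\gr^1j_!P)$. This space is pure of weight $w-2$, since $\delta$ has weight $1$. The kernel of $y\mapsto\bar y$ is $\Hom(\delta,W_{w-2}j_!P)$, which has smaller weights. Hence $\bar y\neq0$ if and only if $y$ has weight $w-2$, and then $\bar y$ has the same type as $y$.

Up to a nonzero constant depending only on $w$, we have
$$\nu(P,x)=\bar y^\dagger\circ j_*(S)\circ\sigma^{(1)}\circ\bar y.$$
By (H3) this is a universal multiple of the norm of $\bar y$ with respect to a polarization. The claim follows from (H2).
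\end{proof}

\subsection{The Main Theorem}

\begin{maintheorem}\label{thm_sign}
For every $\lambda\in\Pi$ the quantum dimension $d(L(\lambda))$ is a nonzero real number. If a shift of $L(\mu)$ occurs in $\gr^i\Delta(\lambda)$, then
$$(-1)^i\,\frac{d(L(\mu))}{d(L(\lambda))}>0.$$
\end{maintheorem}

\begin{proof}
Since $d(\one)=1$, it suffices by the definition of $\Pi$ to prove the inequality for those $\lambda\in\Pi$ with $d(L(\lambda))\neq0$. We use the notation of Lemma~\ref{lm_duality}, with $\Delta'$ at $y_1$ and $\Delta$ at $y_2$.

Put $f_b=\prod_a(z_a-y_b)$ for $b=1,2$. Let $\cL$ be the unitary local system with fibre $\Hom(\one,X^{\otimes N}\otimes\lambda'\otimes\lambda)$ on the open stratum of $Y$. Let $\IC(\cL)$ be its extension to $Y^\circ\cap\{f_1f_2\neq0\}$, a polarized Hodge module of some weight $w$. By Lemma~\ref{lm_dictionary},
$$\cK:=\F^\circ(\Delta',\Delta)$$
is the $!$-extension of $\IC(\cL)$ to $Y^\circ$, and $\F^\circ(\nabla',\nabla)$ is its $*$-extension. So $\cK$ is a mixed Hodge module, and the polarization of $\IC(\cL)$ identifies $\cK^\dagger$ with $\F^\circ(\nabla',\nabla)$.

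\smallskip\noindent
\emph{Step 1: The layers are polarized.} Apply (H3) to $f_2$ on $Y^\circ\cap\{f_1\neq0\}$, and extend by zero across $f_1=0$. This shows that the $\F^\circ(\Delta',J^i\Delta)$ are Hodge submodules of $\cK$. By symmetry the same holds for the $\F^\circ(J^l\Delta',\Delta)$, and hence for the intersections $\F^\circ(J^l\Delta',J^i\Delta)$.

Now apply (H3) to $f_1$ and to the polarized layers obtained from $f_2$. For $0\leq i\leq g$ we find that the subquotient
$$P_i:=\F^\circ(\gr^{g-i}\Delta',\gr^i\Delta)$$
of $\cK$ is pure of weight $w-g$. Its dual $P_i^\dagger$ is the subquotient $\F^\circ(\gr_{g-i}\nabla',\gr_i\nabla)$ of $\cK^\dagger$, and
$$S_i:=\zeta^g\;\F^\circ\big(\sigma'^{(g-i)},\sigma^{(i)}\big)$$
is a polarization. Note that neither the weight nor the constant depends on $i$.

\smallskip\noindent
\emph{Step 2: Isotypic components.} By Lemma~\ref{lm_purity} we have $\gr^i\Delta=\bigoplus_{k,\mu}M_{i,k,\mu}$, where $M_{i,k,\mu}$ is a sum of copies of $L(\mu)\langle k\rangle$. This induces a decomposition $P_i=\bigoplus_{k,\mu}P_{i,k,\mu}$. We claim that it is an orthogonal decomposition of Hodge modules.

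By Lemma~\ref{lm_dictionary}~b), the sheaf $P_{i,k}=\bigoplus_\mu P_{i,k,\mu}$ is an intermediate extension from the locus $U_k$ of the point $y_2$. So the decomposition by $k$ is a decomposition by supports, and (H1) applies to it. It remains to treat the decomposition by $\mu$, and this can be checked locally near the points of $U_k$.

Near such a point there is a small disc containing $y_2$ and exactly $k$ of the $z_a$. There the local system $\cL$ splits orthogonally according to the isotypic components of $X^{\otimes k}\otimes\lambda$. The passage from $\cL$ to $(P_i,S_i)$ is local and additive, so $P_{i,k}$ splits accordingly as a polarized Hodge module. By (K1), the tensor factor of $P_{i,k}$ belonging to the disc is supported on the diagonal, and its value is the degree $k$ part of $\bigoplus_\mu M_{i,k,\mu}$. Hence the local splitting is the splitting into the $P_{i,k,\mu}$. This proves the claim.

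\smallskip\noindent
\emph{Step 3: Evaluation is a Hodge class.} By Lemma~\ref{lm_linked}, the maps $\ev$ and $\coev'$ define an epimorphism and a monomorphism
$$K_*(\Delta',\Delta)\to K(\one\langle N\rangle),\qquad K(\one\langle N\rangle)\to K_!(\nabla',\nabla).$$
By Lemma~\ref{lm_dictionary} these give nonzero morphisms $\ev:j_*\cK\to\delta$ and $\coev':\delta\to j_!\cK^\dagger$.

We claim that $\Hom(j_*\cK,\delta)$ is one-dimensional. It is dual to $H^{-1}$ of the stalk of $j_*\cK$ at the origin. By (K3) this is the multiplicity space of $\one$ in the degree $(N,1,1)$ part of $A^+/(A^+)^2$, where $A=K_*(\Delta',\Delta)\#\B$. That part is a quotient of the degree $N$ part of $(\Delta'\otimes\Delta)/\B^+(\Delta'\otimes\Delta)$. Since $\Delta'$ is free on $\lambda'$, the latter is isomorphic to
$$\lambda'\otimes\Delta_N=(\B_N\otimes\lambda)^*\otimes(\B_N\otimes\lambda),$$
which contains $\one$ exactly once. This proves the claim.

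Consequently $\ev$ spans a mixed Hodge structure, of some type $(p,q)$. By duality $\Hom(\delta,j_!\cK^\dagger)$ is one-dimensional as well, so $\ev^\dagger=\eta\cdot\coev'$ for some $\eta\in\C^\times$.

By Lemma~\ref{lm_duality}~a), the restriction of $\ev$ to $j_*\F^\circ(J^{g-i}\Delta',J^i\Delta)$ factors through $j_*P_i$. Let $x_{i,k,\mu}$ be the resulting morphism on the summand $j_*P_{i,k,\mu}$. If $M_{i,k,\mu}\neq0$, then it is nonzero, because the pairing on the layers is perfect. It arises from $\ev$ by restricting to Hodge submodules and descending to a Hodge quotient. Therefore it spans a substructure of the same type $(p,q)$.

\smallskip\noindent
\emph{Step 4: Comparison of norms.} Consider all triples $(i,k,\mu)$ with $M_{i,k,\mu}\neq0$. By Steps 1--3 and Lemma~\ref{lm_positivity}, the numbers $\nu(P_{i,k,\mu},x_{i,k,\mu})$ are either all zero, or all nonzero with the same argument.

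We now compute them algebraically. Let $\pi$ be the projection of $\gr^i\Delta$ onto $M_{i,k,\mu}$. The induced projection of $P_i$ is self-adjoint by Step 2. The dual of the morphism induced by $\ev$ on $j_*P_i$ is $\eta$ times the morphism induced by $\coev'$ in Lemma~\ref{lm_duality}~b). The exact functor $\F$ carries the map $D$ of Lemma~\ref{lm_pairs} to the map $D$ above. Hence Lemmas~\ref{lm_pairs} and~\ref{lm_duality}~c) give
\begin{align*}
\nu(P_{i,k,\mu},x_{i,k,\mu})
&=-\eta\,\zeta^{-g}\;\ev\circ(1\otimes\pi)\circ\big(\sigma'^{(g-i)}\otimes\sigma^{(i)}\big)^{-1}\circ\coev'\\
&=-\eta\,(-\zeta)^{-g}\chi^{-1}\cdot(-1)^i\,d(M_{i,k,\mu}).
\end{align*}
The factor in front does not depend on $(i,k,\mu)$. For $i=0$ the module is $L(\lambda)$, whose quantum dimension is nonzero by assumption. So all the numbers $(-1)^id(M_{i,k,\mu})$ are positive multiples of $d(L(\lambda))$. Since $d(M_{i,k,\mu})$ is a positive integer times $d(L(\mu))$, the theorem follows.
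\end{proof}

\subsection{Parity of Generators and Relations}

\begin{theorem}\label{thm_parity}
Let $\B$ be a finite Nichols algebra in $\cS$. If a simple object $\mu$ occurs in $\Tor_i^\B(\one,\one)$, then $(-1)^id(L(\mu))>0$. In particular
$$\Hom_\cS\big(\Tor_i^\B(\one,\one),\Tor_j^\B(\one,\one)\big)=0\qquad\text{for $i-j$ odd,}$$
where we disregard the grading.
\end{theorem}
\begin{proof}
We show more generally that if $\lambda\in\Pi$ and $\mu$ occurs in $\Tor_i^\B(\one,L(\lambda))$, then $(-1)^id(L(\mu))/d(L(\lambda))>0$. For $i=0$ we have $\mu=\lambda$.

For $i\geq1$, Lemma~\ref{lm_purity} provides a summand $L(\lambda_1)\langle k\rangle$ of $\gr^1\Delta(\lambda)$ such that $\mu$ occurs in $\Tor_{i-1}^\B(\one,L(\lambda_1))$. Then $\lambda_1\in\Pi$, and $d(L(\lambda_1))/d(L(\lambda))<0$ by Theorem~\ref{thm_sign}. We conclude by induction on $i$, and then take $\lambda=\one$.
\end{proof}

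\section{Examples}

This section is not used in the proofs. We note that $d(\Delta(\lambda))=0$, since otherwise $\one$ would be a direct summand of the free $\B$-module $\Delta(\lambda)^*\otimes\Delta(\lambda)$.

\begin{example}[Rank one]
Let $\B=\C[x]/(x^p)$, with braiding a primitive $p$-th root of unity and $p\geq2$. The module $\Delta(\one)$ has the two layers $\one$ and $L(X)\langle1\rangle$. So $d(L(X))=-1$, as predicted for a generator.
\end{example}

\begin{example}[A non-diagonal Nichols algebra]
Let $\B$ be the $12$-dimensional Fomin-Kirillov algebra over $\mathbb S_3$. Its five quadratic relations decompose as $\one\oplus\mu_1\oplus\mu_2$, with $\mu_1,\mu_2$ of dimension $2$. By \cite{PV16}, the composition factors of $\Delta(\one)$ are $\one,L(X),\one$, and those of $\Delta(\mu_a)$ are $L(\mu_a),L(X),L(\mu_a)$. Hence
$$d(L(X))=-2,\qquad d(L(\mu_1))=d(L(\mu_2))=1.$$
The generator is negative and the relations are positive.
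\end{example}

\begin{example}[Necessity of the assumptions]\label{exm_fail}
With the braiding of the first example, the infinite algebra $\C[x]$ is a connected Hopf algebra with the additional primitive element $x^p$. So it is not a Nichols algebra. Over a field $k$ of characteristic $p$, the same holds for the finite Hopf algebra $k[x]/(x^{p^2})$ with trivial braiding.
\end{example}

\section{Applications to Hopf Algebras and Vertex Algebras}

\subsection{Connected Hopf Algebras}

A Hopf algebra $R$ in $\cS$ is by definition an object of $\cS$, so it has finite length. It is \emph{connected} if the kernels of the iterated coproducts $R\to(R/\one)^{\otimes n}$ exhaust $R$. These kernels form the coradical filtration. The associated graded Hopf algebra $\gr R$ has primitives only in degree one, where they agree with those of $R$. Equivalently, its dual is generated in degree one \cite{HS20}.

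\begin{theorem}\label{thm_Nichols}
Let $R$ be a connected Hopf algebra in a unitary braided fusion category, and let $X$ be its object of primitive elements. Then $R\cong\B(X)$.
\end{theorem}
\begin{proof}
The subalgebra of $\gr R$ generated by $X$ is the Nichols algebra $\B(X)=T(X)/I$. So $\B(X)$ is finite, of length at most that of $R$.

We claim that the Hopf algebra map $T(X)\to R$ kills $I$. Suppose that it kills $I_m$ for all $m<n$. These components generate a Hopf ideal. Modulo this ideal, $I_n$ becomes primitive, and by \eqref{eq_Tor} it becomes isomorphic to $\Tor_2^{\B(X)}(\one,\one)_n$. Its image in $R$ is primitive, so we obtain a morphism
$$\Tor_2^{\B(X)}(\one,\one)_n\longrightarrow X=\Tor_1^{\B(X)}(\one,\one).$$
By Theorem~\ref{thm_parity} this morphism is zero, which proves the claim. If $R$ is generated by $X$, we thus get a surjection $\B(X)\to R$, which is an isomorphism by comparing lengths.

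For general $R$ we apply this special case to the dual of $\gr R$, which is generated by primitives. So this dual is a Nichols algebra, and hence so is $\gr R$. Then $\gr R$ is generated by its primitives, that is, by $X$. Therefore $R$ is generated by $X$, and the special case applies to $R$.
\end{proof}

\subsection{The Andruskiewitsch-Schneider Conjecture}

\begin{corollary}\label{cor_AS}
Every finite-dimensional pointed Hopf algebra $H$ over an algebraically closed field of characteristic zero is generated by grouplike and skew-primitive elements.
\end{corollary}
\begin{proof}
The Hopf algebra and its coradical are defined over the algebraic closure of a finitely generated field, which embeds into $\C$. So we may work over $\C$. Let $G$ be the group of grouplike elements.

For the coradical filtration we have $\gr H=R\#\C G$. Here $R$ is a graded connected Hopf algebra in the category of Yetter-Drinfeld modules over $G$, whose primitives are its degree one part \cite{AS00}. This category is unitary. By Theorem~\ref{thm_Nichols}, $R$ is generated in degree one. So $H$ is generated by the first term $H_1$ of its coradical filtration, which is spanned by grouplike and skew-primitive elements.
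\end{proof}

The same proof shows that a finite-dimensional Hopf algebra is generated by $H_1$ whenever its coradical is a Hopf subalgebra that admits a $C^*$-structure.

It also applies to finite-dimensional pointed coquasi-Hopf algebras over $\C$. There $R$ lives in the Drinfeld center of $\mathrm{Vect}_G^\omega$, see \cite{AP13}, and this category is unitary. By the reduction described in \cite{HLYY20}, we obtain the categorical form of the conjecture, stated in \cite[Conjecture 5.11.10]{EGNO15}.

\begin{corollary}
Every pointed finite tensor category over $\C$ is tensor generated by objects of length two.
\end{corollary}

\subsection{The Logarithmic Kazhdan-Lusztig Correspondence}

Let $\cV$ be a strongly rational vertex operator algebra such that $\cS=\Rep\cV$ is braided equivalent to a unitary category. Let $\cW\subset\cV$ be a conformal subalgebra that is $\N_0$-graded, simple, self-contragredient and $C_2$-cofinite. By a theorem of McRae \cite{McR26}, $\Rep\cW$ is a modular tensor category, in general not semisimple.

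In this category $\cV$ is a commutative algebra. Its modules form a monoidal category $\mathcal T$ of twisted modules, and the local modules form the central subcategory $\cS$. We call $\cW\subset\cV$ \emph{of screening type} if $\mathcal T$ is equivalent, compatibly with $\cS$, to the category of comodules over a connected Hopf algebra in $\cS$. The reconstruction of such a Hopf algebra, in the case that all simple twisted modules are local, is the subject of \cite{CLR23,Len25}.

\begin{corollary}
If $\cW\subset\cV$ is of screening type, then this Hopf algebra is the Nichols algebra of
$$X=\bigoplus_{\mu\text{ simple}}\Ext^1_{\mathcal T}(\mu,\one)\otimes\mu.$$
Moreover $\Rep\cW$ is braided equivalent to the Drinfeld center of the category of $\B(X)$-comodules relative to $\cS$, that is, to the Yetter-Drinfeld modules over $\B(X)$.
\end{corollary}
\begin{proof}
Extensions of the trivial comodule $\mu$ by $\one$ correspond to morphisms from $\mu$ to the primitives. So the first claim is Theorem~\ref{thm_Nichols}. Since $\Rep\cW$ is modular and $\mathcal T$ is rigid, Schauenburg's functor identifies $\Rep\cW$ with the center of $\mathcal T$ relative to $\cS$, see \cite{CLR23,SY24}.
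\end{proof}

For lattice vertex algebras this recovers the corresponding step in \cite{Len25}. It now also covers the two non-diagonal settings suggested in \cite{Len21}, namely orbifolds and affine Lie algebras at positive integer level, whenever the category $\cS$ is unitary.

We have not constructed a subalgebra $\cW$ for a given Nichols algebra. We have also not treated non-unitary $\cS$, except that our results pass to Galois conjugates of unitary categories. This leaves the following question.

\begin{problem}
Prove Theorem~\ref{thm_sign} for an arbitrary braided fusion category over $\C$. The unitary local systems would have to be replaced by variations of Hodge structure, and Step 2 of the proof would need a new argument.
\end{problem}

\end{document}
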